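\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\nr}{\mu_{\mathrm{nr}}}
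\newcommand{\step}[1]{\par\medskip\textsl{Step} #1.\ }

\title[Boundedness of foliated surfaces]{Effective Birationality and Boundedness of Foliated Surfaces without Transverse Projective Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove boundedness theorems for the canonical divisor of a foliation, with no adjoint term and no hypothesis on the Cartier index. Consider the foliations which are not transversely projective, on projective surfaces which are not of general type, for instance on the projective plane. We show that their $m$-canonical maps are birational for all $m$ beyond a universal constant, that their volumes satisfy the descending chain condition, and that those of bounded volume are birationally bounded. The same holds on surfaces of general type with bounded holomorphic Euler characteristic. For these foliations, this answers a question of Hacon and Langer. The main new tool is an inequality which forces a transverse projective structure in the presence of many radial singularities.
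\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The ground field is $\bC$, and all foliations are rank one foliations on projective surfaces. The volume $\vol(\cF)$ and the pluricanonical maps of a foliation $\cF$ are those of $K_\cF$ on a smooth model with reduced singularities.
\medskip

Three theorems govern varieties of general type of a given dimension: a fixed pluricanonical map is birational, bounded volume implies birational boundedness, and the volumes satisfy the descending chain condition (DCC); see \cite{Ale94,HMX14}. For foliated surfaces, the first is false by examples of L\"u \cite{Lu25}. Hacon and Langer \cite[Question~0.4]{HL21} asked whether the third holds, and in particular whether the volumes have a positive minimum; see also \cite[\S3]{Cas21}. Lower bounds are known when $h^0(K_\cF)>0$ \cite{LT24,GHL26}, for hyperelliptic fibrations \cite{LZ26}, and for algebraic leaves of bounded genus \cite{PS19,HJLL24}. Spicer and Tasin \cite{ST26} obtained a DCC result for log canonical foliations on log homogeneous varieties. Effective birationality and boundedness are known once one fixes the Hilbert function, or numerical data which include the index \cite{HL21,Che21,Pas24}.

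The general boundedness theorems available so far replace $K_\cF$ by an adjoint divisor $tK_\cF+(1-t)K_X$ with $t<1$. This approach was developed by Pereira--Svaldi \cite{PS19}, Spicer--Svaldi \cite{SS23}, and recently Chen--Zhu \cite{CZ26}. Its constants depend on $t$, and it does not reach $t=1$.

In this paper we treat $t=1$. We show that on the plane, and on every surface which is not of general type, all three theorems hold as soon as one discards the \emph{transversely projective} foliations. These form a special and well understood class. By \cite{LPT16}, such a foliation is given by a closed rational $1$-form on a generically finite cover, or is a pullback of a Riccati foliation or of a tautological foliation on a polydisk quotient.

\subsection{Two inequalities}
A singular point of $\cF$ is \emph{radial} if the linear part of a generating vector field is a non-zero scalar. We write $N_\cF$ for the normal bundle and $\mu_p$ for the Milnor number. Our first result allows arbitrary singularities of the foliation.

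\begin{thm}[$=$ Theorem~\ref{radial}]\label{A}
Let $\cF$ be a foliation on a smooth projective surface $Y$. If $\cF$ is not transversely projective, then
\[N_\cF^2\leq \tfrac14\vol(Y,K_\cF)+16\sum_{p\ \mathrm{not\ radial}}\mu_p.\]
In particular, a foliation of degree $d\geq1$ on $\bP^2$ with more than $\frac{61}{64}d^2+d+1$ radial singular points is transversely projective.
\end{thm}

For a smooth projective surface $X$, put $\chi^*(X):=\chi(\cO_X)$ if $X$ is of general type, and $\chi^*(X):=1$ otherwise. The second inequality compares $K_X$ with $K_\cF$.

\begin{thm}[see Theorem~\ref{inequality}]\label{B}
There is an absolute constant $C$ with the following property. Let $\cF$ be a foliation with reduced singularities on a smooth projective surface $X$, and assume that $\cF$ is not transversely projective. Let $P$ be the positive part of $K_\cF$. Then
\[K_X\cdot P\leq C\big(\vol(\cF)+\chi^*(X)\big),\qquad \vol(K_\cF+K_X)\leq C\big(\vol(\cF)+\chi^*(X)\big).\]
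\end{thm}

\subsection{Boundedness results}
A foliation which is not transversely projective is automatically of general type (Lemma~\ref{TP}). Here is the main theorem.

\begin{thm}[$=$ Theorem~\ref{main}]\label{C}
Fix a positive integer $\chi_0$. Consider all foliations $\cF$ which are not transversely projective, on surfaces $X$ with $\chi^*(X)\leq\chi_0$. Then:
\begin{enumerate}
\item those with $\vol(\cF)\leq v_0$ are birationally bounded, for every $v_0$;
\item their volumes satisfy the DCC, and so have a positive minimum;
\item $|mK_\cF|$ defines a birational map for every $m\geq m(\chi_0)$;
\item $\#\Bir(X,\cF)\leq C(\chi_0)\vol(\cF)$.
\end{enumerate}
\end{thm}

The case $X=\bP^2$ concerns polynomial vector fields in two variables, of any degree and with any singularities.

\begin{cor}[see Corollary~\ref{plane}]
Theorem~\ref{C} holds with universal constants for the foliations of $\bP^2$ which are not transversely projective. Each of them is Cremona equivalent to a foliation whose degree is bounded in terms of an upper bound for $\vol(\cF)$.
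\end{cor}

The transversely projective foliations must be excluded from (3), even on $\bP^2$ (Example~\ref{example}). We do not settle the question of Hacon and Langer in full. Our arguments do not give the DCC for transversely projective foliations, which include the algebraically integrable ones, nor on surfaces of general type with unbounded $\chi(\cO_X)$.

\subsection{Sketch of proof}
At a regular point, the projective structures on a transversal form an affine space under $N_\cF^{-2}$. This torsor extends over a radial point, because the nearby leaves are parametrized by $\bP^1$. That observation is familiar from the study of radial Kupka components; see \cite{CMP06}. We show that at any other singular point the obstruction has length at most $16\mu_p$, and then follow the method of Reider \cite{Rei88}. If the obstructions are few, the associated rank two bundle is Bogomolov unstable. The destabilizing line bundle gives a section of the torsor with so few poles that its curvature vanishes. This proves Theorem~\ref{A}.

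To use it, we attach to each smooth model $Y$ its \emph{defect} $\vol(\cF)+c_2(Y)-K_Y\cdot K_\cF$. The defect controls all non-radial points in the reduction of singularities, and Theorem~\ref{A} then controls the radial ones. Theorem~\ref{B} is thus reduced to finding one model with small defect and small $c_2$. A minimal model, or a suitable adjoint model, does this unless there is a fibration by rational or elliptic curves of bounded $K_\cF$-degree. In that case we solve a Mittag-Leffler problem along the tangency curve of the fibration. We obtain a second function of small degree, which yields either the required estimate or a Riccati quotient.

Finally, Theorem~\ref{B} lets us apply the adjoint results of \cite{SS23}. The DCC follows by studying dicritical points in families, as in \cite[\S7]{PS19}. Effective birationality follows from Riemann--Roch in the spirit of \cite{HL21}, with an error term independent of the index.

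\medskip
\textbf{Structure of the paper.} Notation and known results are gathered in \S\ref{S2}. Theorems~\ref{A} and~\ref{B} are proved in \S\ref{S3} and \S\ref{S4}. The boundedness statements are deduced in \S\ref{S5}.

\section{Preliminaries}\label{S2}
\subsection{Foliations}
Our reference is \cite{Bru15}. A \emph{model} of $\cF$ is a smooth projective surface $Y$ birational to the given one, with the induced foliation. We denote the canonical and normal divisors of this foliation by $L_Y$ and $N_Y=L_Y-K_Y$. Thus $\cO_Y(-N_Y)\subset\Omega^1_Y$. We write $\chi:=\chi(\cO_Y)$.

If $\cF$ is given near $p$ by $a\,dx+b\,dy$ with $a,b$ coprime, its multiplicity at $p$ is $\nu_p:=\min\{\ord_pa,\ord_pb\}$, and $\mu_p:=\dim\cO_p/(a,b)$. We have
\begin{equation}\label{mu}
\mu(Y):=\sum_p\mu_p=c_2(Y)+L_Y\cdot N_Y.
\end{equation}
Let $\nr(Y)$ be the same sum over the non-radial points. If $\pi:Y'\to Y$ is the blow-up of $p$, with exceptional curve $E$, then
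\begin{equation}\label{blowup}
L_{Y'}=\pi^*L_Y-lE,\qquad l=\begin{cases}\nu_p-1&\text{if $E$ is invariant,}\\ \nu_p&\text{otherwise.}\end{cases}
\end{equation}
By Seidenberg's theorem, repeatedly blowing up the non-reduced singular points of $Y$ leads to a \emph{reduced model} $X$. We call $X\to Y$ the \emph{reduction} of $Y$. A blow-up of a reduced model has $l\in\{-1,0\}$. Hence the numbers
\[v:=\vol(\cF)=\vol(L_X),\qquad v_t:=\vol(L_X+tK_X)\quad(t\geq0),\qquad w:=-L_X\cdot N_X\]
do not depend on the reduced model $X$.

A singular point is \emph{nilpotent} if its linear part is nilpotent, possibly zero. It has \emph{type $(a,b)$} if the foliation is generated by $ax\partial_x+by\partial_y$ in some analytic coordinates, where $a,b$ are coprime positive integers. By Poincar\'e's linearization theorem, radial means type $(1,1)$. The reduction of a non-nilpotent point involves only non-nilpotent points. All its blow-ups have $l=0$, except the last blow-up over a point of type $(a,b)$. That one has $l=1$ and extracts the monomial valuation with weights $(a,b)$; see \cite[Chapter~1]{Bru15}.

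\subsection{Zariski decomposition}\label{chains}
Assume that $v>0$. Let $X$ be a \emph{relatively minimal} model, that is, a reduced model which is not a blow-up of another one. Let $L_X=P+Z$ be the Zariski decomposition. We use the following results of McQuillan \cite{McQ08}, \cite[Chapter~8]{Bru15}.

Each connected component of $\Supp Z$ is a chain $C_1+\dots+C_r$ of smooth invariant rational curves with
\[C_i^2=-b_i\leq-2,\qquad L_X\cdot C_1=-1,\qquad L_X\cdot C_i=0\quad(i>1).\]
The coefficients $z_i$ of $Z$ satisfy
\[1=:z_0>z_1>\dots>z_r>z_{r+1}:=0,\qquad z_{i-1}+z_{i+1}=b_iz_i,\qquad z_r\leq\tfrac12.\]
An initial segment $C_1+\dots+C_j$ contracts to a cyclic quotient singularity, and the foliation is regular on its smooth local cover. On a surface obtained by such contractions, the canonical divisor of the foliation has degree
\begin{equation}\label{orb}
2g-2+m+\sum_i\Big(1-\frac1{n_i}\Big)
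\end{equation}
on an invariant curve of geometric genus $g$. Here $m\geq0$ is an integer, and the $n_i$ are the orders of the quotient singularities on the curve. A positive number of the form \eqref{orb} is at least $1/42$, and such a number is non-zero if some $n_i>6$.

A chain contributes $\sum(b_i-2)z_i=1-z_1-z_r$ to $K_X\cdot Z$ and $-z_1$ to $Z^2$. Therefore
\begin{equation}\label{w}
w=K_X\cdot P-v+\sum_{\text{chains}}(1-z_r).
\end{equation}
We will often use that $D^2\leq\vol(D)$ for a big divisor $D$ on a surface.

\begin{lem}\label{chi}
If $v>0$, then $\chi\geq-v/2$. Moreover, every model $Y$ satisfies $c_2(Y)\geq-2v$ and $K_Y^2\leq\max\{9,3c_2(Y)\}$.
\end{lem}
\begin{proof}
If $\chi<0$, there is a ruling $f:X\to B$ with $g(B)=1-\chi\geq2$. Its general fiber $F$ is not invariant, so $L_X\sim f^*K_B+R$, where $R\geq0$ is the tangency divisor. As $f^*K_B$ is nef, $Z\leq R$. No horizontal invariant curve lies in $R$, so $Z$ is vertical. Thus $P\cdot F=L_X\cdot F\geq1$, and $v=P\cdot L_X\geq2g(B)-2=-2\chi$. The rest follows from the classification of surfaces and the Bogomolov--Miyaoka--Yau inequality.
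\end{proof}

\subsection{Transversely projective foliations}\label{data}
We use Godbillon--Vey triples, as in \cite{Sca97,CLLPT07}. Consider triples $(\omega,\alpha,\beta)$ of rational $1$-forms on $Y$ such that $\omega$ defines $\cF$ and
\[d\omega=\omega\wedge\alpha,\qquad d\alpha=\omega\wedge\beta.\]
The triangular gauge group acts on them by
\begin{equation}\label{gauge}
(\omega,\alpha,\beta)\longmapsto\Big(f\omega,\ \alpha-\frac{df}f+g\omega,\ \frac1f\big(\beta+g\alpha+\tfrac12g^2\omega-dg\big)\Big),
\end{equation}
where $f\neq0$ and $g$ are rational functions. We call an orbit a \emph{projective datum}. The action on the pairs $(\omega,\alpha)$ is simply transitive, so two data have representatives $(\omega,\alpha,\beta+q\omega)$ and $(\omega,\alpha,\beta)$. Their difference $q\omega^{\otimes2}$ is a well defined rational section of $\cO_Y(-2N_Y)$.

The \emph{curvature} $(d\beta-\alpha\wedge\beta)\otimes\omega$ is invariant under \eqref{gauge}. It is a rational section of $\cO_Y(K_Y-N_Y)$. Adding $q\omega^{\otimes2}$ to a datum adds
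\begin{equation}\label{curv}
\big((dq-2q\alpha)\wedge\omega\big)\otimes\omega
\end{equation}
to its curvature.

\begin{definition}
The foliation $\cF$ is \emph{transversely projective} if it has a projective datum with zero curvature.
\end{definition}

This property is preserved by dominant pullback, and Riccati foliations have it.

\begin{lem}\label{TP}
Assume that $\cF$ is not transversely projective. Then it does not become so on any generically finite cover, and $v>0$.
\end{lem}
\begin{proof}
We may take the cover to be Galois. By \eqref{curv}, the curvature is an affine function of the datum. So the average of the conjugates of a flat datum is flat, and it descends.

By the Brunella--McQuillan--Mendes classification \cite{McQ08}, \cite[Chapters~8 and~9]{Bru15}, a foliation with $v=0$ is a fibration, a Riccati, turbulent or Hilbert modular foliation, or has Kodaira dimension zero. Turbulent foliations and those of Kodaira dimension zero are given by closed forms on a cover. So all of these are transversely projective; see \cite{LPT16} for the modular case.
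\end{proof}

\subsection{Adjoint boundedness}
A set of foliations is \emph{birationally bounded} if each is birational to a fiber of one projective family of foliated surfaces over a base of finite type. We quote the following result; see also \cite{CZ26}.

\begin{thm}[{\cite[Theorems~1.1--1.4 and~1.6]{SS23}}]\label{SS}
There are a rational number $0<\epsilon<1$ and positive integers $m_0,C_0$ such that the following hold for foliations of general type and their reduced models $X$.
\begin{enumerate}
\item The system $|m_0(L_X+\epsilon K_X)|$ defines a birational map.
\item $\#\Bir(X,\cF)\leq C_0v_\epsilon$.
\item The foliations with $v_\epsilon$ below a given bound are birationally bounded.
\end{enumerate}
\end{thm}

\section{Radial singularities}\label{S3}
In this section we prove Theorem~\ref{A}.

\begin{thm}\label{radial}
If $\cF$ is not transversely projective, then every model $Y$ satisfies
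\[N_Y^2\leq\tfrac14\vol(L_Y)+16\nr(Y).\]
If moreover $Y=\bP^2$ and $\cF$ has degree $d$, then it has at most $\frac{61}{64}d^2+d+1$ radial points.
\end{thm}
\begin{proof}
We drop the subscript $Y$ from $L_Y$ and $N_Y$.

\step{1} In this step, we attach a rank two bundle to $\cF$.

Let $U$ be the regular locus of $\cF$. Call a projective datum \emph{regular} at $p\in U$ if it has a representative which is holomorphic at $p$ with $\omega(p)\neq0$. Two regular data have holomorphic difference, and a regular datum has holomorphic curvature. Regular data exist locally: if $\cF$ is defined by $dy+s\,dx$, take
\begin{equation}\label{standard}
(dy+s\,dx,\ s_y\,dx,\ s_{yy}\,dx).
\end{equation}
So they form a torsor under $\cO_U(-2N)$. This torsor is the preimage of $1$ in an extension $\cE_U$ of $\cO_U$ by $\cO_U(-2N)$. The direct image $\cE$ of $\cE_U$ on $Y$ is reflexive, hence locally free. It fits into an exact sequence
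\[0\to\cO_Y(-2N)\to\cE\to\cI\to0,\]
where $\cI$ is an ideal sheaf cosupported on $Y\setminus U$. Thus $c_1(\cE)=-2N$, and $c_2(\cE)$ is the colength $\ell$ of $\cI$.

\step{2} In this step, we show that $\ell\leq16\nr(Y)$.

Let $\omega=a\,dx+b\,dy$ define $\cF$ near a singular point $p$, and put $s:=a/b$. Formula \eqref{standard} gives a regular datum $\sigma_1$ on $\{b\neq0\}$. Exchanging $x$ and $y$ gives a regular datum $\sigma_2$ on $\{a\neq0\}$. The transformation \eqref{gauge} with $f=1/s$ and $g=-s_y/s-s_x/s^2$ carries the first two forms of $\sigma_1$ to those of $\sigma_2$. Comparing the third forms, we get $\sigma_1-\sigma_2=q\omega^{\otimes2}$, where
\begin{equation}\label{q}
a^2q=ss_{yy}-\frac12s_y^2+s_{xy}-\frac{s_xs_y}s+\frac{s_{xx}}s-\frac32\frac{s_x^2}{s^2}.
\end{equation}
In particular $q\in(ab)^{-4}\cO_p$. Therefore $a^4\sigma_2$ on $\{a\neq0\}$ and $a^4\sigma_1-a^4q\omega^{\otimes2}$ on $\{b\neq0\}$ glue to a section of $\cE$ on a punctured neighborhood of $p$. This section extends over $p$, so $a^4\in\cI_p$. By symmetry $b^4\in\cI_p$. Hence $\cI_p$ has colength at most $16\mu_p$.

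If $p$ is radial, we make the same computation in analytic coordinates with $s=-y/x$. The right side of \eqref{q} is then $x^{-2}(0-\frac12+1-1+2-\frac32)=0$. So $\sigma_1$ and $\sigma_2$ glue, and $\cI_p=\cO_p$.

\step{3} In this step, we conclude by Bogomolov's theorem.

We may assume that $N^2>\ell$. Then $N$ or $-N$ is big. Since a line subsheaf of $\Omega^1_Y$ is never big \cite{Bog78}, $N$ is big. As $c_1(\cE)^2>4c_2(\cE)$, Bogomolov's instability theorem \cite{Bog78,Rei88} gives a saturated subsheaf $\cO_Y(M-N)\subset\cE$ such that $M$ is big and
\[M^2\geq N^2-\ell.\]
This subsheaf is not contained in $\cO_Y(-2N)$, because $-M-N$ is not effective. So it maps injectively to $\cI\subset\cO_Y$, with image $\cO_Y(-D)$ for an effective divisor $D\sim N-M$.

The rational section of this subsheaf which maps to $1$ is a projective datum. Locally on $U$, it differs from a regular datum by a section of $\cO(-2N+D)$. Its curvature is non-zero by hypothesis, and has poles bounded by $2D$ by \eqref{curv}. It follows that
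\[K_Y-N+2D\sim L-2M\]
is linearly equivalent to an effective divisor. Hence $\vol(L)\geq4\vol(M)\geq4(N^2-\ell)$, as required.

On $\bP^2$ we have $N^2=(d+2)^2$ and $\vol(L)\leq(d-1)^2$, so $\nr\geq\frac3{64}d^2$. Since $\mu=d^2+d+1$, the last assertion follows.
\end{proof}

\section{Comparison of the two canonical divisors}\label{S4}
In this section $\cF$ is not transversely projective, so $v>0$. The letter $C$ denotes absolute constants.

\begin{thm}\label{inequality}
We have $w\leq C(v+\chi^*)$, and $v_t\leq C(v+\chi^*)$ for $0\leq t\leq3$.
\end{thm}

The number $K_X\cdot P$ is the same on all reduced models, and is at most $w+v$ by \eqref{w}. So this implies Theorem~\ref{B}.

\subsection{The defect of a model}
\begin{definition}
The \emph{defect} and the \emph{size} of a model $Y$ are
\begin{align*}
\delta(Y)&:=v+c_2(Y)-K_Y\cdot L_Y=v+\mu(Y)-L_Y^2,\\
S(Y)&:=1+v+\delta(Y)+|c_2(Y)|.
\end{align*}
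The two expressions for $\delta(Y)$ agree by \eqref{mu}.
\end{definition}

\begin{lem}\label{defect}
Let $Y$ be a model.
\begin{enumerate}
\item We have $\delta(Y)\geq0$, and there is a model $Y'$ without nilpotent points such that $S(Y')\leq6S(Y)$.
\item If $Y$ has no nilpotent points, then
\[v\leq\vol(L_Y)\leq v+\sum\frac1{ab},\]
with one term for each point of some type $(a,b)$. Moreover, $\nr(Y)\leq2\delta(Y)$ and $w\leq c_2(Y)+\mu(Y)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $X\to Y$ be the reduction, and let $\nu_i,l_i$ be the numbers attached to its blow-ups. By \eqref{blowup}, a blow-up changes the defect by $1-l_i$. Also $\delta(X)\geq\mu(X)$, because $v\geq L_X^2$.

A connected component of the union of the invariant exceptional curves is a negative definite tree. If it consists of $n$ curves, then its $n-1$ crossings are singular points of $\cF$. It contains a further singular point by the Camacho--Sad separatrix theorem \cite[Chapter~3]{Bru15}. So $\mu(X)$ is at least the number of invariant exceptional curves, and
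\[\delta(Y)=\delta(X)+\sum(l_i-1)\geq\sum(\nu_i-1)\geq0.\]
In particular, at most $\delta(Y)$ centers have multiplicity at least two.

A nilpotent point of multiplicity one leads to a point of multiplicity at least two within two blow-ups. Indeed, write the vector field as $(y+A_1)\partial_x+A_2\partial_y$ with $A_1,A_2$ of order at least two, and let $c$ be the coefficient of $x^2$ in $A_2$. In the chart $y=ux$, the linear part at the origin is $cx\partial_u$. If $c=0$, we are done. Otherwise the new point has the same form as the old one, and its constant $c$ is zero because the coefficient of $\partial_x$ is divisible by $x$. Hence at most $2\delta(Y)$ centers are nilpotent of multiplicity one.

Let $Y'$ be obtained by blowing up only the nilpotent centers. There are at most $3\delta(Y)$ of them, and only those of multiplicity one increase the defect, each by one. Thus $\delta(Y')\leq3\delta(Y)$ and $|c_2(Y')|\leq|c_2(Y)|+3\delta(Y)$.

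(2) Now $L_X=\pi^*L_Y-\sum E_p$, with one curve $E_p$ for each point $p$ of some type $(a,b)$. Vanishing to order $m$ along $E_p$ imposes at most $m^2/2ab+O(m)$ conditions on sections of $mL_Y$. This gives the bounds on $\vol(L_Y)$. It follows that
\[\delta(Y)\geq v+\mu(Y)-\vol(L_Y)\geq\mu(Y)-\sum\frac1{ab}\geq\frac12\nr(Y).\]
Finally, a blow-up increases $-L\cdot N$ by $l(l+1)$. So $w\leq-L_Y\cdot N_Y+2\mu(Y)=c_2(Y)+\mu(Y)$.
\end{proof}

The next proposition is the only place in this section where Theorem~\ref{radial} is applied.

\begin{prop}\label{size}
Every model $Y$ satisfies $w\leq CS(Y)$, and $v_t\leq CS(Y)$ for $0\leq t\leq3$.
\end{prop}
\begin{proof}
By Lemma~\ref{defect}, we may assume that $Y$ has no nilpotent points. We drop $Y$ from the notation.

\step{1} In this step, we bound $\mu$ and $w$.

By \eqref{mu}, Noether's formula and Lemma~\ref{chi},
\[N^2=L\cdot N-K\cdot L+K^2=\mu-3c_2+12\chi-v+\delta\geq\mu-3c_2-7v.\]
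By Theorem~\ref{radial} and Lemma~\ref{defect}(2), $N^2\leq\frac14(v+\mu)+32\delta$. So $\mu\leq CS$, and then $w\leq CS$.

\step{2} In this step, we bound $v_t$.

Put $D:=L+tK$. Since $v_t\leq\vol(D)$, we may assume that $D$ is big. We have $L^2\leq v+\mu$, $K\cdot L\leq v+c_2$ and $K^2\leq\max\{9,3c_2\}$, so $D^2\leq CS$. Let $J$ be the negative part of $D$. On the span of its components, let $\|\cdot\|$ be the norm given by minus the intersection form. Then
\[\vol(D)=D^2+\|J\|^2,\qquad\|J\|^2=-L\cdot J-tK\cdot J.\]

Contract successively the $(-1)$-curves in $\Supp J$ and its images until none is left, obtaining $\pi:Y\to Y_0$. Write $K=\pi^*K_{Y_0}+E$. Then $K_{Y_0}\cdot\pi_*J\geq0$, and $\|E\|^2=c_2(Y)-c_2(Y_0)\leq2S$ by Lemma~\ref{chi}. Hence
\[-K\cdot J\leq-E\cdot J\leq\sqrt{2S}\,\|J\|.\]

Let $J'\geq0$ be the negative part of $L$ relative to $\Supp J$. Thus $L-J'$ is non-negative on the components of $J$ and zero on those of $J'$, and $J'$ is at most the negative part of $L$. So $\vol(L)\geq(L-J')^2=L^2+\|J'\|^2$. As $\vol(L)\leq v+\mu=L^2+\delta$, we get
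\[-L\cdot J\leq-J'\cdot J\leq\sqrt\delta\,\|J\|.\]
Together these give $\|J\|\leq\sqrt\delta+3\sqrt{2S}$, and so $\vol(D)\leq CS$.
\end{proof}

\subsection{Fibrations of bounded degree}
It remains to find a model of small size. We first treat the case in which adjunction does not supply one. The use of heights below is in the tradition of \cite{Ere98}, and Step~5 exploits the cofactor of a Darboux polynomial.

\begin{prop}\label{thin}
Let $X$ be a relatively minimal model. Let $f:X\to B$ be a fibration whose general fiber $F$ has genus at most one, and put $k:=L_X\cdot F$. There is a constant $C(k)$, depending only on $k$, such that:
\begin{enumerate}
\item if $F$ is rational, then some model $Y$ has $S(Y)\leq C(k)(v+1)$;
\item if $F$ is elliptic, then $\chi\leq C(k)(v+1)$.
\end{enumerate}
\end{prop}
\begin{proof}
The symbol $O(\cdot)$ denotes an upper bound with a constant depending only on $k$. As $L_X$ is big, $k\geq1$. In particular $F$ is not invariant.

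\step{1} In this step, we choose a polarization.

In each chain of $Z$, contract the longest initial segment made of vertical curves. Let $\bar X\to B$ be the result, and let $\bar L$ be the pushforward of $L_X$. By \S\ref{chains}, $\vol(\bar L)=v$, and $\bar L$ is non-negative on every curve which is vertical or not invariant.

All local computations at a point $p\in\bar X$ take place on the smooth local cover, whose degree we denote by $n_p$. We let $\partial$ be a semi-invariant generator of the foliation there, and $x$ a coordinate on $B$ centered at $f(p)$. The equations $\partial x=0$ define an effective divisor $R$ with $\bar L\sim f^*K_B+R$. It contains every vertical invariant curve and no horizontal invariant curve. Hence $\bar L+2F$ is nef.

Put $H:=\bar L+3F$ and $h:=H^2$. Since $R\equiv H-(2g(B)+1)F$ and $H\cdot R\geq0$,
\begin{equation}\label{h}
2\leq h\leq v+6k,\qquad g(B)\leq h,\qquad H\cdot R\leq h.
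\end{equation}

\step{2} In this step, we show that the horizontal part of $R$ degenerates at only $O(h)$ points.

Let $\Gamma$ be a horizontal component of $R$, of multiplicity $e-1$. As $R\cdot F=k$, such components exist, there are at most $k$ of them, and $2\leq e\leq k+1$. Near $p\in\Gamma$, let $\psi$ be a reduced equation of $\Gamma$, and write
\[\partial x=\eta\psi^{e-1},\qquad a:=\eta\,(\partial\psi)^{e-1}.\]
Since $\Gamma$ is not invariant, $a$ does not vanish identically on any branch of $\Gamma$. On $\Gamma$ it equals $\partial^ex/(e-1)!$, so it transforms as a section of $e\bar L-f^*K_B$. For a branch $\gamma$ of $\Gamma\subset\bar X$ at $p$, put $c_\gamma:=\ord_\gamma(a^{n_p})/n_p\geq0$. Summing over all branches of all horizontal components, we obtain
\begin{equation}\label{cost}
\sum_\gamma c_\gamma=\sum_\Gamma(e\bar L-f^*K_B)\cdot\Gamma\leq\sum_\Gamma eH\cdot\Gamma\leq2h.
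\end{equation}
Call $p$ \emph{good} if $a(p)\neq0$, and \emph{bad} otherwise. At a good point, $\Gamma$ is the only component of $R$, and on the local cover it is smooth and transverse to the foliation. We claim that there are $O(h)$ bad points. We distinguish three kinds.

If $n_p\leq6$, then $c_\gamma\geq1/6$ for every branch at $p$, and \eqref{cost} applies.

Suppose that $n_p>6$ and the leaf through $p$ lies in a fiber. Its closure is a component of $R$, of $H$-degree at least $1/42$ by \eqref{orb}. There are at most $42h$ such curves. Each meets the horizontal part of $R$ in at most $k$ points.

Suppose that $n_p>6$ and the leaf through $p$ does not lie in a fiber. Choose coordinates $(u,s)$ with $\partial=\partial_u$. Write $x$ as a unit times $\prod_{i=1}^d(u-u_i)$, where the $u_i$ are Puiseux series in $s$ of positive order. They are not all equal, since otherwise $R$ would be vertical near $p$. Let $\rho:=\min\ord_s(u_i-u_j)$, and substitute $u=u_1+s^\rho U$. Then
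\[x=s^{d\rho}\big(\tau(U)+\text{terms of positive order in }s\big),\]
where $\tau$ is a polynomial with at least two distinct roots. So $\tau$ has a critical point which is not a root. It lifts to a Puiseux root $u_0$ of $\partial x$, along which
\[\ord_sx=d\rho,\qquad\ord_s\partial^jx\geq(d-j)\rho\quad\text{for all }j.\]
Thus $u_0$ defines a horizontal branch $\gamma$ of $R$, of some multiplicity $e-1\leq d-1$. As $p$ is bad, $\partial^ex(p)=0$, so $d>e$. Therefore
\[c_\gamma\geq\Big(1-\frac ed\Big)\ord_\gamma x\geq\frac1{k+2},\]
and \eqref{cost} applies again. This proves the claim.

\step{3} In this step, we construct a rational function $\xi$ of small degree.

Fix one horizontal component $\Gamma$ of $R$. Fix a non-zero rational $1$-form $\theta=\theta(x)dx$ on $B$ with $O(h)$ zeros and poles. Near a general point of $\Gamma$, let $x_0$ be the local first integral which equals $x$ on $\Gamma$. The principal part along $\Gamma$ of
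\[\wp:=\frac1{\theta(x)(x-x_0)}\]
does not depend on the coordinate $x$.

We examine it near an arbitrary $p\in\Gamma$. With $\partial_1:=(\partial\psi)^{-1}\partial$, we have
\[x_0=\sum_{j\geq0}\frac{(-\psi)^j}{j!}\partial_1^jx,\qquad x-x_0=\psi^e\Big(\frac{\eta}{e\,\partial\psi}+\psi(\cdots)\Big).\]
Both $\eta$ and $\partial\psi$ divide $a$. So $1/(x-x_0)$ has the same principal part as $b/(a^j\psi^e)$, for some holomorphic $b$ and some $j=O(1)$.

Let $m:=\lceil2\max c_\gamma\rceil$, the maximum being over the branches of $\Gamma$ at $p$. Then $x^m/a^2$ is regular on the normalization of $\{\psi=0\}$. The function $a$ lies in the Jacobian ideal of $\psi$, hence in the conductor of this curve. It follows that $x^m\in(a,\psi)$. Putting $m_p:=m(j+e)$, we get $x^{m_p}\in(a^j,\psi^e)$. Therefore $x^{m_p}/(x-x_0)$ has the principal part of a local section of $\cO(e\Gamma)$. By averaging, this section may be taken on $\bar X$.

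We have $m_p=0$ at good points, and $\sum m_p=O(h)$ by Step~2. Choose a divisor $\fm\geq\sum m_pf(p)+(\theta)_0$ on $B$ with $2g(B)\leq\deg\fm=O(h)$. Then $\wp$ defines a global section of $\cO_{\bar X}(e\Gamma+f^*\fm)/\cO_{\bar X}(f^*\fm)$.

If $F$ is rational, then $R^1f_*\cO_{\bar X}=0$. If $F$ is elliptic, then $R^1f_*\cO_{\bar X}$ is a line bundle of degree $-\chi$; here we may assume that $\chi>\deg\fm$, since otherwise (2) holds. In both cases $H^1(\bar X,f^*\fm)=0$. So there is a rational function $\xi$ with principal part $\wp$ along $\Gamma$, whose polar divisor $G$ satisfies $G\leq e\Gamma+f^*\fm$.

Let $B^\circ$ be the complement of $\Supp\fm$, of the poles of $\theta$, and of the images of the bad points. It omits $O(h)$ points. Over $B^\circ$ the map $\xi:\bar X\dashrightarrow\bP^1$ is a morphism, since $x-x_0$ is a unit times $\psi^e$ at a good point.

\step{4} In this step, we bound the differential equation satisfied by $\xi$.

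Let $D$ be the derivation of $\bC(X)$ tangent to $\cF$ with $\theta(D)=1$. The polar divisor $G'$ of $\xi':=D\xi$ is at most $2G+R+f^*\fm$. Thus $G$ and $G'$ are nef, of degree $O(1)$ on $F$ and $O(h)$ on $H$. By the Hodge index theorem,
\begin{equation}\label{GG}
G\cdot G'\leq2(H\cdot G)(H\cdot G')/h=O(h).
\end{equation}

Put $K:=\bC(B)$. Call $\zeta\in\overline K$ \emph{small} if $[K(\zeta):K]=O(1)$ and $\zeta$ has degree $O(h)$ on the curve with function field $K(\zeta)$. Smallness is preserved by a bounded number of field operations, and by taking roots of polynomials of bounded degree. By \eqref{h} and a discriminant estimate, a field generated over $K$ by $O(1)$ small elements has genus $O(h)$. So $\theta$ has $O(h)$ zeros on the corresponding curve, and $D$ also preserves smallness.

The image of $(f,\xi,\xi')$ is a surface in $B\times\bP^1\times\bP^1$. Its degree on the curves $B\times\{\mathrm{pt}\}$ is at most $G\cdot G'$. Hence there is an irreducible relation $Q(\xi,\xi')=0$ of bounded degree with small coefficients in $K$. The field $K':=K(\xi,\xi')$ is stable under $D$.

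\step{5} In this step, we assume that $K'/K$ has genus zero. We show that if $E$ is a horizontal invariant curve with $E\cdot F=O(1)$ on which $\xi$ is finite, then $\xi|_E$ is small.

The irreducible rational plane curves of bounded degree form a constructible family. So they can be parametrized simultaneously, over finite covers of finitely many strata. Hence there is a field $K_1$, generated over $K$ by $O(1)$ small elements, such that $K_1K'=K_1(y)$, and $\xi,\xi'$ are rational functions of $y$ of bounded degree with small coefficients. Differentiating the expression for $\xi$ gives $Dy=A_1/A_2$. Here $A_1,A_2\in K_1[y]$ have bounded degree and small coefficients, and $A_2$ is monic.

Choose a place of $K_1(y)$ over the place of $K'$ defined by $E$. Since $E$ is invariant and not contained in $R$, the derivation $D$ preserves its local ring and its maximal ideal. If the place is $y=\infty$, we are done. Otherwise it is given by a monic polynomial $\Pi\in K_1[y]$ of bounded degree, and
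\[A_2D\Pi=M\Pi\qquad\text{for some }M\in K_1[y].\]
It suffices to show that $\Pi$ has small coefficients.

Write $M=M_0+cA_2$, where $c\in K_1$ and $M_0$ has no term of degree $\deg A_2$. For a place $b$ of $K_1$, let $\ord_b$ be the Gauss valuation on $K_1[y]$. There are integers $n_b\geq0$ with $\sum n_b=O(h)$ such that $\ord_bA_2\geq-n_b$, and $\ord_b(A_2D\phi)\geq-n_b$ whenever $\ord_b\phi=0$. Choose $\lambda\in K_1$ with $\ord_b(\lambda\Pi)=0$. Then
\[A_2D(\lambda\Pi)=(M+A_2D\lambda/\lambda)\,\lambda\Pi.\]
By Gauss's lemma, $M+A_2D\lambda/\lambda$ has valuation at least $-n_b$. Subtracting the appropriate multiple of $A_2$ gives $\ord_bM_0\geq-2n_b$. Thus $M_0$ has small coefficients.

Put $\nabla:=D-M_0/A_2$, so that $\nabla\Pi=c\Pi$. Let $V_0$ be the space of polynomials of degree at most $\deg\Pi$, and let
\[V_{i+1}:=\{\phi\in V_i\mid\nabla\phi\in V_i\}.\]
These are $K_1$-subspaces containing $\Pi$. They stabilize after $O(1)$ steps at a $\nabla$-stable space $V$. By linear algebra, $V$ has a basis $(\phi_i)$ with small coefficients. If $\dim V=1$, then $\Pi$ has small coefficients, because it is monic.

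Suppose that $\dim V\geq2$. By L\"uroth's theorem, the ratios $\phi_i/\phi_j$ generate a field $K_1(z)$. We have
\[D(\phi_i/\phi_j)=(\phi_j\nabla\phi_i-\phi_i\nabla\phi_j)/\phi_j^2.\]
So $D$ preserves the coordinate rings of the standard affine charts of the projective curve parametrized by $(\phi_i)$. By \cite{Sei66}, it preserves their integral closures. Hence $D$ has no pole on $\bP^1_{K_1}$, which means that $Dz$ is a polynomial in $z$ of degree at most two. Then, on a finite cover, $\cF$ is the pullback of a Riccati foliation. This contradicts Lemma~\ref{TP}.

\step{6} In this step, we show that for general $c\in\bC$, the normalization $G_c$ of the curve $\{\xi=c\}$ has total ramification $O(h)$ over $B$.

The degree of $G_c\to B$ is at most $2k$. So it suffices to count the branch points in $B^\circ$. Each is the image of a point of $G_c\cap E$, where $E\subset\bar X$ is a ramification curve of $(f,\xi)$ on which $\xi$ is not constant. Let $E'$ be the divisorial valuation of $K'$ induced by $E$.

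If $E'$ is ramified over $K(\xi)$, then the branch point is a pole of a coefficient of $Q$, or a zero of $\operatorname{Res}_{\xi'}(Q,\partial Q/\partial\xi')|_{\xi=c}$. There are $O(h)$ such points. The curves $E\subset R$ contribute at most $G\cdot R\leq G\cdot H=O(h)$ points.

In the remaining case, $E\not\subset R$ and $E$ has ramification index $n\geq2$ over $E'$. Then $D$ generates the foliation at the generic point of $E$. If $E$ were not invariant, $D$ would send a uniformizer of $E'$ to an element of $K'$ of order $n-1$ along $E$. This is impossible, as all such orders are divisible by $n$. So $E$ is invariant, and hence horizontal. The generic fiber of $f$, of genus at most one, is then a ramified cover of the curve defined by $K'/K$. By Riemann--Hurwitz, this curve has genus zero, and the sum of $E\cdot F$ over all such $E$ is $O(1)$. By Step~5, these curves meet $G_c$ in $O(h)$ points.

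\step{7} In this step, we finish the proof.

Let $Y$ be the minimal resolution of the normalization of $B\times\bP^1$ in $\bC(X)$, taken with respect to $(f,\xi)$. On $Y$, the curve $G_c$ is a smooth fiber of a morphism. By Step~6 and \eqref{h},
\[K_Y\cdot G_c=\deg K_{G_c}=O(h).\]
If $F$ is elliptic, then $K_Y-(\chi-2)F$ is pseudo-effective by the canonical bundle formula. Intersecting with $G_c$ gives $\chi=O(h)$, which is (2).

Let $F$ be rational. We first bound $L_Y\cdot G_c$, the number of tangencies of $\cF$ with $G_c$. At a point of tangency, take coordinates $(u,\xi-c)$, and let $\ord$ denote the order along $G_c$. The tangency order is $\ord\partial\xi$, the ramification order of $G_c\to B$ is $\ord x_u$, and $\partial u$ is a unit. If $\ord\partial\xi>\ord x_u$, then $\partial x=x_u\partial u+x_\xi\partial\xi$ has order $\ord x_u$. Since $\partial\xi=\xi'\theta(x)\partial x$, in all cases
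\[\ord\partial\xi\leq\ord x_u+\max\{0,\ord(\xi'\theta(x))\}.\]
By Step~6 and \eqref{GG}, we conclude that $L_Y\cdot G_c=O(h)$.

The Cartier divisor $A:=F+G_c$ is nef, and $K_Y$ is non-negative on the curves of $A$-degree zero. So $K_Y+3A$ is nef by the cone theorem. Therefore
\[-K_Y^2\leq6K_Y\cdot A+9A^2=O(h),\qquad-K_Y\cdot L_Y\leq3A\cdot L_Y=O(h).\]
Since $-2v\leq c_2(Y)\leq12-K_Y^2$, we obtain $S(Y)=O(v+h)=O(v+1)$. This is (1).
\end{proof}

\subsection{Choice of a model}
\begin{proof}[Proof of Theorem~\ref{inequality}]
By Proposition~\ref{size}, it is enough to find a model $Y$ with $S(Y)\leq C(v+\chi^*)$. Let $X$ be a relatively minimal model.

\step{1} In this step, we assume that $X$ is not ruled.

Let $Y$ be the minimal model of the surface $X$. Then $K_Y\cdot L_Y\geq0$ and $0\leq c_2(Y)\leq12\chi$. So
\[S(Y)\leq1+2v+24\chi.\]
This suffices unless $Y$ has Kodaira dimension one and $\chi\geq v+26$. In that case $K_Y\equiv aF$, where $F$ is an elliptic fiber and $a\geq\chi-2$. From $\delta(Y)\geq0$ we get
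\[(\chi-2)L_Y\cdot F\leq v+12\chi\leq13(\chi-2).\]
Thus $L_X\cdot F=L_Y\cdot F\leq13$, and Proposition~\ref{thin}(2) gives $\chi\leq C(v+1)$.

\medskip
From now on $X$ is ruled. Fix a positive integer $C_1$ for which Proposition~\ref{size} holds, and put $T:=2C_1+3$.

\step{2} In this step, we assume that $L_X+TK_X$ is pseudo-effective.

Then $L_X+3K_X$ is big. Contract successively the $(-1)$-curves in its negative part. We reach a model $Y$ on which the Zariski decomposition $L_Y+3K_Y=A+J$ has $A^2=v_3$ and $K_Y\cdot J\geq0$. By Noether's formula, $\chi\leq1$ and Lemma~\ref{chi},
\begin{align*}
-K_Y\cdot A&\geq-K_Y\cdot L_Y-3K_Y^2\\
&=\delta(Y)+2c_2(Y)-v-36\chi\geq S(Y)-8v-37.
\end{align*}
On the other hand, $(L_Y+TK_Y)\cdot A\geq0$. Together with Proposition~\ref{size}, this gives
\[-2C_1K_Y\cdot A\leq A^2\leq C_1S(Y).\]
Hence $S(Y)\leq16v+74$.

\step{3} In this step, we assume that $L_X+TK_X$ is not pseudo-effective.

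Since $P$ is nef and big and $\lfloor Z\rfloor=0$, there is an effective $\Delta\sim_\bQ P$ such that $(X,\frac1T(Z+\Delta))$ is $\frac12$-lc. The MMP of this pair is a morphism $X\to X_1$ to a Mori fiber space. If the base is a curve, then $X$ has a ruling with $L_X\cdot F<2T$, and Proposition~\ref{thin}(1) applies.

Otherwise $X_1$ is a $\frac12$-lc del Pezzo surface of Picard number one. By \cite{Ale94}, its minimal resolution $\rho:Y\to X_1$ belongs to a bounded family. The pushforward of $P$ to $Y$ is nef, and that of $Z$ has coefficients less than one. So $L_Y\leq\rho^*\rho_*L_Y+\Exc(\rho)$ by the negativity lemma. It follows that
\[-T\rho^*K_{X_1}+\Exc(\rho)-L_Y\]
is pseudo-effective. The big divisor $L_Y$ therefore has bounded degree. Hence $c_2(Y)$ and $K_Y\cdot L_Y$ are bounded, and $S(Y)\leq2v+C$.
\end{proof}

\section{Boundedness of foliated surfaces}\label{S5}
\subsection{The main theorem}
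\begin{thm}\label{main}
Fix a positive integer $\chi_0$. For the foliations which are not transversely projective and have $\chi^*\leq\chi_0$, the following hold.
\begin{enumerate}
\item Those with $v\leq v_0$ are birationally bounded, for every $v_0$.
\item Their volumes satisfy the DCC.
\item On a reduced model $X$, the system $|mL_X|$ defines a birational map for all $m\geq m(\chi_0)$.
\item $\#\Bir(X,\cF)\leq C(\chi_0)v$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) follows at once from Theorems~\ref{inequality} and~\ref{SS}(3).

\step{1} In this step, we prove (2).

Suppose that a sequence $\cF_i$ has strictly decreasing volumes. By (1), the $\cF_i$ are birational to the fibers of a family $\cY\to T$ over points $t_i$. Pass to a subsequence, and replace $T$ by a minimal closed subset containing infinitely many $t_i$. Then $T$ is irreducible, and each proper closed subset contains only finitely many $t_i$. So we may freely replace $T$ by an \'etale cover of an open subset. We may therefore assume that $\cY\to T$ is smooth, that the geometric generic fiber is a reduced model, and that the singular set of the foliation is a disjoint union of sections. Let $Y_i$ be the fiber over $t_i$.

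A flat projective datum on the geometric generic fiber would specialize to almost all $Y_i$. So there is none, and this fiber is of general type by Lemma~\ref{TP}. After shrinking, we can write $mL_{Y_i}\sim A_i+D_i$, where $A_i$ is ample and $D_i$ is the fiber of a fixed effective divisor. We may assume that the components of this divisor are flat over $T$ with integral fibers. The negative part of $L_{Y_i}$ is supported on $D_i$. It is determined by its support and by intersection numbers which do not depend on $i$. Thus $\vol(L_{Y_i})$ takes finitely many values, and we may assume that it is a constant $v^+$.

After shrinking again, no $Y_i$ has a nilpotent point. Along each singular section, the trace and determinant of the linear part define a morphism $(\operatorname{tr}^2:\det):T\to\bP^1$. It is not identically $((a+b)^2:ab)$ for any positive integers $a,b$, because the generic fiber is reduced. So each type $(a,b)$ occurs on only finitely many $Y_i$. The number of singular points of $Y_i$ is constant. By Lemma~\ref{defect}(2),
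\[\vol(\cF_i)\leq v^+\qquad\text{and}\qquad\vol(\cF_i)\to v^+.\]
This is impossible for a strictly decreasing sequence.

\step{2} In this step, we prove (4) and bound the number of chains.

From now on $C$ may depend on $\chi_0$. By (2), $v\geq1/C$. So Theorem~\ref{inequality} becomes $w\leq Cv$ and $v_\epsilon\leq Cv$. Part (4) follows from Theorem~\ref{SS}(2).

Let $X$ be relatively minimal, and let $\sigma$ be the number of chains of $Z$. By Theorem~\ref{SS}(1), $K_X\cdot P\geq-v/\epsilon$. Each term of the sum in \eqref{w} is at least $1/2$. Hence
\begin{equation}\label{linear}
K_X\cdot P\leq Cv,\qquad\sigma\leq Cv.
\end{equation}

\step{3} In this step, we prove (3).

Let $\Theta$ be the fractional part of $mZ$, so that $mL_X-\lfloor mZ\rfloor=mP+\Theta$. On one chain, the coefficients $\vartheta_i$ of $\Theta$ satisfy $\vartheta_i\leq\min\{1,mz_i\}$. Put $\vartheta_0=\vartheta_{r+1}=0$. The chain contributes
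\[\sum(b_i-2)\vartheta_i\leq m\sum(b_i-2)z_i\leq m\]
to $K_X\cdot\Theta$. Its contribution to $-\Theta^2$ is
\[\sum_{i=1}^r(b_i-2)\vartheta_i^2+\sum_{i=0}^r(\vartheta_i-\vartheta_{i+1})^2\leq m+2m.\]
Here we used that the $z_i$ are monotone, and that the fractional part of $mz$ has total variation $2m$ on $0\leq z\leq1$.

If $mv>K_X\cdot P$, then $h^2(mP+\Theta)=0$. By Riemann--Roch, Lemma~\ref{chi} and \eqref{linear}, for $m\geq C$ we get
\[h^0(mL_X)\geq\chi+\tfrac12m^2v-\tfrac12mK_X\cdot P-2m\sigma\geq\tfrac12m^2v-Cmv.\]

Let $M$ be a general member of the movable part of $|m_0(L_X+\epsilon K_X)|$. It is an irreducible curve, and $P\cdot M\leq Cv$ by \eqref{linear}. Every section of $mL_X$ vanishes along $\lceil mZ\rceil$. So the restrictions of these sections to $M$ span a space of dimension at most
\[mP\cdot M+1\leq Cmv.\]
For $m\geq m(\chi_0)$, some non-zero section therefore vanishes on $M$. Then $|mL_X-M|\neq\emptyset$. Since $|M|$ defines a birational map, so does $|mL_X|$.
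\end{proof}

\subsection{Foliations of the plane}
\begin{cor}\label{plane}
For every $v_0$ there is an integer $d(v_0)$ with the following property. A foliation of $\bP^2$ which is not transversely projective and has volume at most $v_0$ is Cremona equivalent to a foliation of degree at most $d(v_0)$.
\end{cor}
\begin{proof}
Otherwise, take a sequence whose minimal degrees tend to infinity. Arrange it in a smooth family $\cY\to T$, as in Step~1 above. By semicontinuity and Castelnuovo's criterion, the geometric generic fiber is rational. A birational map from this fiber to $\bP^2$ specializes to almost all members of the sequence. This bounds their minimal degrees, a contradiction.
\end{proof}

We end with a plane example of the phenomenon discovered in \cite{Lu25}.

\begin{example}\label{example}
Let $g\geq2$ and $n=2g+2$. Let $\cF$ be the foliation of $\bP^2$ given by the pencil
\[(s-1)y^2=sx^n-x-1.\]
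Its moduli map is non-constant and agrees with that of the pencil $y^2=sx^n-x-1$. The latter defines a foliation of degree at most two. By \cite{LT24}, the volume of a foliation given by a fibration equals the modular invariant $\kappa$, which depends only on the moduli map. So $0<v\leq1$.

On the resolved fibration, the fiber over $s=1$ is $2\Gamma+\sum E_j$. Here $\Gamma$ is fixed pointwise by $y\mapsto-y$, and the $E_j$ are $(-2)$-curves of $K_\cF$-degree $-1$. Thus $P\cdot\Gamma=g-1$. As $\Gamma$ is invariant, an anti-invariant section of $mK_\cF$ vanishes along $\Gamma$. If such a section is non-zero, then $mv\geq g-1$. So for $m<g-1$ all sections are invariant under the involution, and $|mK_\cF|$ is not birational.
\end{example}

\end{document}
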